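\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Instability of self-similar blow-up for the Yang--Mills equation\\ in the absence of symmetry}
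\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $SO(5)$ Yang--Mills equation on $(1+5)$-dimensional Minkowski space has a self-similar blow-up solution, found in closed form by Bizo\'n. It is stable under equivariant perturbations, and in simulations it governs generic equivariant blow-up. We prove that it is unstable once the symmetry assumption is dropped. The linearised equation has a ten-dimensional space of smooth mode solutions with a growth rate $0.07<\lambda_*<0.1$, which come neither from gauge transformations nor from the Poincar\'e group. For the nonlinear equation, we show that the smooth finite energy data which blow up with this profile, at any point and in any Lorentz frame, form a meagre set. The modes are found by decomposing perturbations under the stabiliser of the blow-up solution, an idea used by Weissenbacher, Koch and Donninger to prove mode stability for wave maps. No step of the proof requires a computer.
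\end{abstract}

\section{Introduction}
The Yang--Mills equation is the non-abelian version of Maxwell's equations. Let $\g=\mathrm{so}(5)$, equipped with an invariant inner product, and let $A=A_\mu\,dx^\mu$ be a $\g$-valued one-form on Minkowski space $\R^{1+5}$ with signature $(-,+,\dots,+)$. We write
\[
D_\mu=\partial_\mu+[A_\mu,\cdot\,],\qquad F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu].
\]
The critical points of the action $\int\langle F_{\mu\nu},F^{\mu\nu}\rangle\,dt\,dx$ satisfy
\begin{equation}\label{eq:YM}
D^\mu F_{\mu\nu}=0 .
\end{equation}
Five is the lowest spatial dimension in which \eqref{eq:YM} is energy-supercritical. This case has been proposed as a model for gravitational collapse \cite{BT,Biz}.

\subsection{The blow-up solution}
For $u,v\in\R^5$ put $u\wedge v=uv^T-vu^T\in\g$, and let $e_1,\dots,e_5$ be the standard basis. Bizo\'n \cite{Biz} found the solution
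\begin{equation}\label{eq:bizon}
A^\star_0=0,\qquad A^\star_j(t,x)=\frac{8\,x\wedge e_j}{5t^2+3|x|^2},
\end{equation}
which is smooth for $t<0$ and whose curvature blows up at $(t,x)=(0,0)$. In polar coordinates $x=r\omega$ it reads
\begin{equation}\label{eq:polar}
A^\star=(1-w)\,\Omega,\qquad \Omega=\omega\,d\omega^T-d\omega\,\omega^T,\qquad w=\frac{5(1-z)}{5+3z},\qquad z=\frac{r^2}{t^2}.
\end{equation}
Connections of the form $(1-w(t,r))\Omega$ are called equivariant. Within this class, $A^\star$ is nonlinearly stable \cite{Don14,CDGH}, and numerical evidence indicates that it is the generic blow-up profile \cite{BT}. Whether the stability survives general perturbations has remained open. For wave maps the corresponding question was recently answered affirmatively \cite{WKD,DM1,DM2}. We show that for $A^\star$ the answer is negative.

\subsection{Symmetries of the Yang--Mills equation}
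Equation \eqref{eq:YM} is invariant under the Poincar\'e group, under dilations, and under the gauge transformations
\[
g\cdot A=gAg^{-1}-dg\,g^{-1},\qquad g(t,x)\in SO(5).
\]
The solution $A^\star$ is fixed by the dilations, whose generator is $S=t\partial_t+x^j\partial_j$. It is also fixed by $O(5)$, acting simultaneously on $x$ and, by conjugation, on $\g$. Translations move the blow-up point. A Lorentz transformation $L\in SO^+(1,5)$ produces another self-similar solution, the pull-back $A^L$ of $A^\star$ by $L$. An instability is only meaningful if it persists modulo all these transformations.

\subsection{Self-similar coordinates}
For the Cauchy problem we use the temporal gauge $A_0=0$. With $E_j=F_{0j}$ and $B_{ij}=F_{ij}$, the triple $U=(A,E,B)$ solves
\begin{equation}\label{eq:sys}
\partial_tA_j=E_j,\qquad \partial_tE_j=D_iB_{ij},\qquad \partial_tB_{ij}=D_iE_j-D_jE_i,
\end{equation}
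subject to the constraints
\begin{equation}\label{eq:con}
B_{ij}=\partial_iA_j-\partial_jA_i+[A_i,A_j],\qquad D_jE_j=0 .
\end{equation}
Let $\cX$ be the set of data $u=(A,E,B)$ in $H^\infty(\R^5)=\bigcap_mH^m(\R^5)$ which satisfy \eqref{eq:con}. As a closed subset of a separable Fr\'echet space, $\cX$ is a second countable Baire space. Equivariant pairs $(A,E)$ satisfy $D_jE_j=0$ automatically. Hence a radial cut-off yields elements of $\cX$ which agree with the data of $A^\star$ at $t=-1$ on any given ball.

We pose data at $t=0$. For $p=(T,X)$ with $T>0$, let
\[
C_p=\{(t,x): 0\le t<T,\ |x-X|\le T-t\}.
\]
Any smooth connection on $C_p$ can be put in temporal gauge by integrating in $t$. Let $\BB$ be the closed unit ball of $\R^5$. If $U$ is a smooth solution in $C_p$, we define for $y\in\BB$ and $\tau\ge-\log T$
\begin{equation}\label{eq:simvar}
U^p(\tau,y)=\big(\e^{-\tau}A,\ \e^{-2\tau}E,\ \e^{-2\tau}B\big)(T-\e^{-\tau},\,X+\e^{-\tau}y).
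\end{equation}
The profile $Q_L$ is the triple $(A_j,F_{0j},F_{ij})$ of $A^L$ on $\{t=-1\}\times\BB$. A map $g\in C^\infty(\BB;SO(5))$ acts on triples by $g\cdot U=(g\cdot A,gEg^{-1},gBg^{-1})$, and we set
\[
\dist(U,U')=\inf_g\|g\cdot U-U'\|_{L^\infty(\BB)} .
\]
Differences of triples transform by conjugation, so this is a gauge-invariant pseudometric. We say that $U$ \emph{blows up at $p$ with profile $Q_L$} if $\dist(U^p(\tau),Q_L)\to0$ as $\tau\to\infty$.

\subsection{Mode instability and nonlinear instability}
The linearisation of \eqref{eq:YM} at $A^\star$ is
\begin{equation}\label{eq:lin}
D^\mu f_{\mu\nu}+[a^\mu,F^\star_{\mu\nu}]=0,\qquad f_{\mu\nu}=D_\mu a_\nu-D_\nu a_\mu ,
\end{equation}
where $D$ and $F^\star$ belong to $A^\star$. We study it in the cone $C=\{t<0,\ |x|\le -t\}$. Smoothness in $C$ always includes the lateral boundary.

\begin{definition}\label{def:mode}
A \emph{mode solution} with growth rate $\lambda\in\R$ is a smooth solution $a$ of \eqref{eq:lin} in $C$ whose components $a_\mu$ are homogeneous of degree $-1-\lambda$ in $(t,x)$. It is \emph{trivial} if $a=D\chi$ for some smooth $\chi:C\to\g$.
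\end{definition}

Relative to $A^\star$, such a solution grows like $(-t)^{-\lambda}=\e^{\lambda\tau}$. Translations generate mode solutions with $\lambda=1$, and Lorentz transformations generate mode solutions with $\lambda=0$. Our first result exhibits growing modes of a different origin.

\begin{theorem}\label{thm:mode}
There are a number $\lambda_*\in(\frac7{100},\frac1{10})$ and a linear map $K\mapsto a_K$ from $\mathrm{so}(5)$ to the mode solutions with growth rate $\lambda_*$, such that $a_K$ is non-trivial for every $K\neq0$. Moreover, for $K\ne0$ the solution $a_K$ is not the sum of an infinitesimal gauge transformation and an infinitesimal Poincar\'e transformation of $A^\star$.
\end{theorem}

Our second result concerns the nonlinear equation. It holds on the whole of $\cX$, with no assumption that the data are close to those of $A^\star$.

\begin{theorem}\label{thm:generic}
There are numbers $\delta_L>0$, $L\in SO^+(1,5)$, and a dense $G_\delta$ subset $\mathcal G\subset\cX$ with the following property. If the solution $U$ with data $u\in\mathcal G$ is smooth in a cone $C_p$, then
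\[
\limsup_{\tau\to\infty}\,\dist\big(U^p(\tau),Q_L\big)\ge\delta_L\qquad\text{for every }L\in SO^+(1,5).
\]
In particular, the data whose solution blows up at some point with one of the profiles $Q_L$ form a meagre subset of $\cX$.
\end{theorem}

Thus $A^\star$ is not asymptotically stable modulo its symmetries, however small and smooth the perturbations are required to be.

\begin{remark}
The argument has three parts.
\begin{itemize}
\item As in \cite{WKD}, we separate variables using the representation theory of the stabiliser. We work in the sector of the adjoint representation of $O(5)$. There a stream function turns \eqref{eq:lin} into two coupled radial wave equations in nine spatial dimensions.
\item For each real $\lambda>0$, the resulting ordinary differential equation is symmetric with respect to a Jacobi weight that depends on $\lambda$. Its free part has lowest eigenvalue $(\lambda+3)(\lambda+4)$, which tends to $12$ as $\lambda\to0$. One diagonal entry of the attractive potential is everywhere at least $\frac{25}2$. This excess produces the growing mode.
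\item Two solutions that stay near the profile cannot differ mainly in an unstable direction. A local solution of the constraints lets us perturb any such solution in the direction of $a_K$, and no change of the blow-up point can compensate for this.
\end{itemize}
\end{remark}

\begin{remark}
The theorems are consistent with the equivariant results, and with the conjectured genericity of $A^\star$ in the equivariant class, because $a_K$ is not equivariant. The instability is slow: a tenfold amplification takes more than ten decades of $T-t$. We do not classify all unstable modes or describe the eventual fate of the perturbed solutions, and we make no claim about higher dimensions.
\end{remark}

\subsection{Related work}
\subsubsection{The equivariant case}
Self-similar Yang--Mills fields were first constructed by Cazenave, Shatah and Tahvildar-Zadeh \cite{CST}. The solution \eqref{eq:bizon} is the ground state of a countable family \cite{Biz}, whose excited members are unstable already in the equivariant class; see \cite{Biz26} for recent work on these. Donninger \cite{Don14} reduced the equivariant nonlinear stability of $A^\star$ to equivariant mode stability, which was then proved by Costin, Donninger, Glogi\'c and Huang \cite{CDGH}. Glogi\'c \cite{Glo22,Glo24} and Donninger and Ostermann \cite{DO23,DO24} extended the theory to larger spacetime regions and to the higher-dimensional solutions of Bizo\'n and Biernat \cite{BB}. All these results assume equivariance.

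\subsubsection{Blow-up without symmetry}
Weissenbacher, Koch and Donninger \cite{WKD} decoupled the linearised wave maps equation by means of the stabiliser of the blow-up solution and proved mode stability in three dimensions. Donninger and Moscatelli treated higher dimensions \cite{DM1} and proved nonlinear stability \cite{DM2}. The closest work for gauge fields is that of Greilhuber and Wallauch \cite{GW}. They use a decomposition under $SO(5)$ to prove that the Weinkove soliton of the five-dimensional Yang--Mills \emph{heat flow} is mode stable without symmetry. In each of these cases, dropping the symmetry adds only modes generated by symmetries of the equation, in contrast with Theorem~\ref{thm:mode}.

Our modes are parametrised by infinitesimal rotations. In this respect they resemble the rotational instabilities of blow-up known for critical problems in two dimensions \cite{BW,MRR,KK}, where the blow-up is not self-similar.

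\subsubsection{Methods}
Gauge-invariant scalar potentials for perturbations of spherically symmetric backgrounds are classical in relativity \cite{GS}; see \cite{SHB} for gauge-invariant perturbation theory of non-abelian fields. Section~\ref{sec:ode} uses the Birman--Schwinger principle. The use of many derivatives to control the essential spectrum follows \cite{MRRS,DM2}. Invariant cones are a standard tool in invariant manifold theory \cite{BJ}. Our solution of the Gauss constraint is an instance of Gromov's observation that underdetermined linear operators often have differential right inverses \cite{Gro}.

\subsection{Overview}
Section~\ref{sec:red} reduces the linearised equation in the adjoint sector. Section~\ref{sec:ode} solves the resulting eigenvalue problem and proves Theorem~\ref{thm:mode}. Section~\ref{sec:flow} studies the nonlinear flow near the gauge orbit of a profile, and Section~\ref{sec:generic} proves Theorem~\ref{thm:generic}. Two elementary computations are carried out in Appendix~\ref{app}.

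\section{Symmetries and reducing the equation}\label{sec:red}
In this section $v_1,\dots,v_4$ is an orthonormal basis of $T_\omega S^4$, so that $\Omega(v_i)=\omega\wedge v_i$. The matrices $v_i\wedge v_j$, $i<j$, and $\omega\wedge v_i$ form a basis of $\g$ adapted to the splitting $\g=\mathrm{so}(4)\oplus\R^4$. For distinct $i,j,l$,
\begin{equation}\label{eq:comm}
[\omega\wedge v_i,\omega\wedge v_j]=-v_i\wedge v_j,\qquad
[\omega\wedge v_i,v_i\wedge v_j]=\omega\wedge v_j,\qquad
[\omega\wedge v_i,v_j\wedge v_l]=0 .
\end{equation}
The indices $\alpha,\beta$ take the values $t,r$ and are raised with the metric $-dt^2+dr^2$. We write $\Box_2=-\partial_t^2+\partial_r^2$.

\subsection{The curvature of the blow-up solution}
From \eqref{eq:polar}, \eqref{eq:comm} and $d\Omega(v_i,v_j)=2v_i\wedge v_j$ we obtain
\begin{equation}\label{eq:curv}
F^\star_{tr}=0,\qquad F^\star(\partial_\alpha,v_i)=-\partial_\alpha w\ \omega\wedge v_i,\qquad F^\star(v_i,v_j)=(1-w^2)\,v_i\wedge v_j .
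\end{equation}
The following non-degeneracy property will be used in the nonlinear analysis.

\begin{lemma}\label{lem:curv}
At every point of $C$, the kernel of the two-form $F^\star$ is the line spanned by $S$. For every spacelike hyperplane $\Pi$, the map $F^\star:\Lambda^2\Pi\to\g$ is an isomorphism.
\end{lemma}

\begin{proof}
Off the axis we have $0\le w<1$ and $dw\ne0$. The five covectors $dw$ and $v_i\cdot d\omega$ are independent and annihilate $S$. By \eqref{eq:curv}, $F^\star$ therefore induces an isomorphism $\Lambda^2(\R^{1+5}/\R S)\to\g$. The same holds on the axis, where $F^\star_{0j}=0$ and $F^\star_{ij}=\frac{16}{5t^2}e_i\wedge e_j$. In $C$ the vector $S$ is causal, and hence transverse to $\Pi$.
\end{proof}

\subsection{The adjoint sector}
The stabiliser $O(5)$ acts on functions $\chi:S^4\to\g$ by $\chi\mapsto R\chi(R^T\cdot)R^T$. Under $O(4)$, the algebra $\g$ splits into the inequivalent irreducible pieces $\mathrm{so}(4)$ and $\R^4$. By Frobenius reciprocity, the adjoint representation occurs exactly twice in $L^2(S^4;\g)$. We choose the two copies as follows. For $K\in\g$, let
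\begin{equation}\label{eq:Kpm}
K_+(\omega)=K,\qquad K_-(\omega)=\sigma K\sigma,\qquad \sigma=1-2\omega\omega^T .
\end{equation}
Then $\frac12(K_++K_-)$ and $\frac12(K_+-K_-)$ are the components of $K$ in $\mathrm{so}(4)$ and $\R^4$. If $K\neq0$, neither vanishes identically, so the functions $K_\pm$ are linearly independent.

Let $\cD=d_\omega+(1-w)[\Omega,\cdot\,]$ be the angular part of $D$, and let $\Delta_\cD$ be the associated Laplacian on the unit sphere.

\begin{lemma}\label{lem:ang}
With $c_\pm=\pm1-w$, we have
\[
\cD K_\pm=c_\pm[\Omega,K_\pm],\qquad \Delta_\cD K_\pm=-c_\pm^2\big(\tfrac52K_\pm-\tfrac12K_\mp\big).
\]
\end{lemma}

\begin{proof}
Since $\sigma^{-1}d\sigma=2\Omega$, we have $d_\omega K_-=-2[\Omega,K_-]$. Together with $d_\omega K_+=0$, this gives the first identity. The covariant divergence of $\Omega$ is
\[
\omega\wedge\Delta_{S^4}\omega+(1-w)\sum_i[\Omega(v_i),\Omega(v_i)]=0 .
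\]
Applying the first identity twice therefore yields $\Delta_\cD K_\pm=c_\pm^2\sum_i\ad(\omega\wedge v_i)^2K_\pm$. By \eqref{eq:comm}, the operator $-\sum_i\ad(\omega\wedge v_i)^2$ equals $2$ on $\mathrm{so}(4)$ and $3$ on $\R^4$. It thus maps $K_\pm$ to $(K_++K_-)\pm\frac32(K_+-K_-)=\frac52K_\pm-\frac12K_\mp$.
\end{proof}

\subsection{Reducing the linearised equation}
We introduce
\[
b_\pm=r(1\mp w),\qquad b=\diag(b_+,b_-),\qquad N=\frac12\begin{pmatrix}5&-1\\-1&5\end{pmatrix},
\]
and the symmetric $2\times2$ matrix $V(z)$ with entries
\begin{equation}\label{eq:V}
V_{+-}=\frac{8(5-z)}{(5+3z)^2},\qquad V_{++}=5V_{+-},\qquad
V_{--}=\frac{25}2\left(1+\frac{(1-z)^2(255+58z-9z^2)}{(5-z)^2(5+3z)^2}\right).
\end{equation}
A function on $C$ will be called \emph{regular} if it is a smooth function of $t<0$ and $z\in[0,1]$.

\begin{lemma}\label{lem:red}
Let $G=(G_+,G_-)$ be a regular solution of
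\begin{equation}\label{eq:G}
\Big(-\partial_t^2+\partial_r^2+\frac8r\partial_r\Big)G+\frac{V(z)}{t^2}\,G=0 ,
\end{equation}
and put $\varphi=r^4bG$. For every $K\in\g$, the one-form
\begin{equation}\label{eq:aK}
a_K=\sum_\pm b_\pm^{-2}\big(\partial_r\varphi_\pm\,dt+\partial_t\varphi_\pm\,dr\big)K_\pm
\end{equation}
extends smoothly to $C$ and solves \eqref{eq:lin}. Its linearised curvature satisfies
\begin{equation}\label{eq:frt}
f_{rt}=\sum_\pm(NbG)_\pm K_\pm .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{The equations in the adjoint sector.} Let $r>0$, and consider any one-form $a=\sum_\pm a^\pm_\alpha(t,r)\,dx^\alpha K_\pm$. The background has no $t$- or $r$-component and $a$ has no angular component. By Lemma~\ref{lem:ang},
\[
f_{\alpha\beta}=\sum_\pm f^\pm_{\alpha\beta}K_\pm,\qquad
f(\partial_\alpha,v_i)=-\cD_{v_i}a_\alpha=-\sum_\pm c_\pm a^\pm_\alpha[\Omega(v_i),K_\pm],\qquad f(v_i,v_j)=0,
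\]
where $f^\pm_{\alpha\beta}=\partial_\alpha a^\pm_\beta-\partial_\beta a^\pm_\alpha$. In the metric $-dt^2+dr^2+r^2d\omega^2$, the components of \eqref{eq:lin} along $\partial_\beta$ and $v_i$ are
\begin{align*}
r^{-4}\partial^\alpha(r^4f_{\alpha\beta})+r^{-2}\Delta_\cD a_\beta&=0,\\
r^{-2}\partial^\alpha\big(r^2f(\partial_\alpha,v_i)\big)+[a^\alpha,F^\star(\partial_\alpha,v_i)]&=0 .
\end{align*}
By \eqref{eq:curv} and $\partial_\alpha c_\pm=-\partial_\alpha w$, the left-hand side of the second equation is
\[
-\sum_\pm\Big(r^{-2}\partial^\alpha(r^2c_\pm a^\pm_\alpha)+a^\pm_\alpha\partial^\alpha c_\pm\Big)[\Omega(v_i),K_\pm]
=-\sum_\pm\frac{\partial^\alpha(b_\pm^2a^\pm_\alpha)}{r^2c_\pm}\,[\Omega(v_i),K_\pm].
\]
Write $\mathbf a_\alpha=(a^+_\alpha,a^-_\alpha)$ and $\mathbf f_{\alpha\beta}=(f^+_{\alpha\beta},f^-_{\alpha\beta})$. Using Lemma~\ref{lem:ang} in the first equation, we conclude that \eqref{eq:lin} holds provided that
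\begin{equation}\label{eq:two}
\partial^\alpha(r^4\mathbf f_{\alpha\beta})=Nb^2\mathbf a_\beta,\qquad \partial^\alpha(b^2\mathbf a_\alpha)=0 .
\end{equation}

\smallskip\noindent
\textbf{The stream function.} For \eqref{eq:aK} we have $b^2\mathbf a_t=\partial_r\varphi$ and $b^2\mathbf a_r=\partial_t\varphi$. The second equation in \eqref{eq:two} then holds identically. The first says that $r^4\mathbf f_{rt}-N\varphi$ has vanishing derivatives in $r$ and $t$. Since $\mathbf f_{rt}=\partial^\alpha(b^{-2}\partial_\alpha\varphi)$, both \eqref{eq:lin} and \eqref{eq:frt} follow from
\begin{equation}\label{eq:phi}
\partial^\alpha(b^{-2}\partial_\alpha\varphi)=r^{-4}N\varphi .
\end{equation}
Put $\vartheta=b^{-1}\varphi=r^4G$. The left-hand side of \eqref{eq:phi} equals $b^{-1}\Box_2\vartheta-(\Box_2b^{-1})\vartheta$. Hence \eqref{eq:phi} is equivalent to
\begin{equation}\label{eq:W}
\Box_2\vartheta=r^{-2}\,\mathcal W\vartheta,\qquad \mathcal W=r^2b\,\Box_2b^{-1}+r^{-2}bNb .
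\end{equation}
In Appendix~\ref{app:V} we compute $\mathcal W=12-zV(z)$. Because
\[
\big(\Box_2-12r^{-2}\big)(r^4G)=r^4\big(\Box_2+8r^{-1}\partial_r\big)G,
\]
equation \eqref{eq:W} is the same as \eqref{eq:G}.

\smallskip\noindent
\textbf{Smoothness.} We have $1-w=\frac{8z}{5+3z}$ and $1+w=\frac{2(5-z)}{5+3z}$. So $r^{-3}b_+$ and $r^{-1}b_-$ are regular and nowhere zero, and $r^{-7}\varphi_+$ and $r^{-5}\varphi_-$ are regular. It follows that
\[
a^+_t,\qquad r^{-1}a^+_r,\qquad r^{-2}a^-_t,\qquad r^{-3}a^-_r
\]
are regular. Now $r\,dr=x^jdx^j$, and $x^TKx=0$ implies that $r^2K_-=r^2K-2(xx^TK+Kxx^T)$ is a polynomial. Thus $a_K$ is smooth in $C$, and it solves \eqref{eq:lin} on the axis by continuity.
\end{proof}

\section{Existence of the unstable mode}\label{sec:ode}
We now separate off the dilations. If $G=(-t)^{-3-\lambda}\psi(z)$, then the components of $a_K$ are homogeneous of degree $-1-\lambda$, and \eqref{eq:G} becomes
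\begin{equation}\label{eq:ode}
\cJ_\lambda\psi=V\psi,\qquad
\cJ_\lambda=-4z(1-z)\partial_z^2-\big(18-(18+4\lambda)z\big)\partial_z+(\lambda+3)(\lambda+4).
\end{equation}

\begin{proposition}\label{prop:ode}
For some $\lambda_*\in(\frac7{100},\frac1{10})$, equation \eqref{eq:ode} with $\lambda=\lambda_*$ has a non-zero solution $\psi\in C^\infty([0,1];\R^2)$.
\end{proposition}

The proof uses the following bounds, which are verified in Appendix~\ref{app:bounds}. With $\zeta=1-z\in[0,1]$,
\begin{equation}\label{eq:bounds}
0<V_{+-}\le0.5+1.1\,\zeta,\qquad 12.5\le V_{--}\le12.5+5.1\,\zeta^2 .
\end{equation}
All decimal numbers in this paper are exact.

\subsection{Locating the growth rate}
For $0<\lambda<1$ let $m_\lambda=z^{7/2}(1-z)^{\lambda-1}$, and let $\langle\cdot,\cdot\rangle_\lambda$ be the inner product of $L^2((0,1),m_\lambda dz;\R^2)$. Then
\begin{equation}\label{eq:SL}
\cJ_\lambda\psi=-m_\lambda^{-1}\big(4z^{9/2}(1-z)^\lambda\psi'\big)'+(\lambda+3)(\lambda+4)\psi .
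\end{equation}
This operator is symmetric on polynomials and preserves their degree. The orthonormal polynomials for the weight $m_\lambda$ therefore form a basis of eigenfunctions in each component. Comparing leading coefficients, we find the eigenvalues $(2n+\lambda+3)(2n+\lambda+4)$, $n\ge0$. We write $\cJ_\lambda$ also for the self-adjoint closure. The operator $\cJ_\lambda^{-1/2}V\cJ_\lambda^{-1/2}$ is compact and self-adjoint, and its largest eigenvalue is
\[
\mu(\lambda)=\sup_\psi\frac{\langle V\psi,\psi\rangle_\lambda}{\langle\cJ_\lambda\psi,\psi\rangle_\lambda}>0,
\]
where $\psi$ ranges over the non-zero $\R^2$-valued polynomials.

\begin{lemma}\label{lem:mu}
The function $\mu$ is continuous on $(0,1)$, and $\mu(\frac7{100})>1>\mu(\frac1{10})$.
\end{lemma}

\begin{proof}
Use the orthonormal polynomials to represent $\cJ_\lambda^{-1/2}V\cJ_\lambda^{-1/2}$ as a matrix on the fixed space $\ell^2(\mathbb N_0;\R^2)$. Their coefficients are continuous in $\lambda$ by the Gram--Schmidt formulas, so each matrix entry is continuous in $\lambda$. The $(n,n')$ entry is bounded by $\|V\|_\infty(n+1)^{-1}(n'+1)^{-1}$. By dominated convergence the matrix is continuous in the Hilbert--Schmidt norm. Hence $\mu$ is continuous.

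For $\lambda=\frac7{100}$, the constant test function $\psi=(0,1)$ gives
\[
\mu(\tfrac7{100})\ge\frac{12.5}{3.07\cdot4.07}=\frac{12.5}{12.4949}>1 .
\]

For $\lambda=\frac1{10}$ we use the positive supersolution $h=(h_+,h_-)=(3+5\zeta,\ 50+20\zeta)$. We have $\cJ_\lambda1=12.71$ and $\cJ_\lambda\zeta=31.11\,\zeta-0.4$. With \eqref{eq:bounds} and $V_{++}=5V_{+-}$ we obtain
\begin{align*}
\big((\cJ_\lambda-V)h\big)_+&\ge36.13+155.55\,\zeta-(0.5+1.1\,\zeta)(65+45\,\zeta)\\
&=3.63+61.55\,\zeta-49.5\,\zeta^2\ \ge1,\\
\big((\cJ_\lambda-V)h\big)_-&\ge627.5+622.2\,\zeta-(12.5+5.1\,\zeta^2)(50+20\,\zeta)-(0.5+1.1\,\zeta)(3+5\,\zeta)\\
&=1+366.4\,\zeta-260.5\,\zeta^2-102\,\zeta^3\ \ge1 .
\end{align*}
Given a polynomial $\psi$, write $\psi_\pm=h_\pm s_\pm$. An integration by parts in \eqref{eq:SL}, in which the boundary terms vanish, gives
\begin{align*}
\langle(\cJ_\lambda-V)\psi,\psi\rangle_\lambda
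={}&\sum_\pm\int_0^1\frac{((\cJ_\lambda-V)h)_\pm}{h_\pm}\,\psi_\pm^2\,m_\lambda\,dz
+\sum_\pm\int_0^14z(1-z)h_\pm^2(s_\pm')^2\,m_\lambda\,dz\\
&+\int_0^1V_{+-}h_+h_-(s_+-s_-)^2\,m_\lambda\,dz\ \ge\ \frac1{70}\langle\psi,\psi\rangle_\lambda .
\end{align*}
Since $V$ is bounded, this implies $\mu(\frac1{10})<1$.
\end{proof}

\subsection{Smoothness at the singular points}
\begin{proof}[Proof of Proposition~\ref{prop:ode}]
By Lemma~\ref{lem:mu}, $\mu(\lambda)=1$ for some $\lambda=\lambda_*\in(\frac7{100},\frac1{10})$. So there is $\psi\ne0$ in the domain of $\cJ_\lambda$ with $\cJ_\lambda\psi=V\psi$. It is smooth in $(0,1)$. Put $\phi=(\cJ_\lambda-(\lambda+3)(\lambda+4))\psi$. Then
\begin{equation}\label{eq:flux}
4z^{9/2}(1-z)^\lambda\psi'(z)=-\int_0^z\phi\,m_\lambda=\int_z^1\phi\,m_\lambda .
\end{equation}
Indeed, these identities hold for polynomials by \eqref{eq:SL}, and they pass to limits in the graph norm. By the equation, $\phi$ is the product of $\psi$ with a matrix that is smooth on $[0,1]$.

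Near $z=1$, \eqref{eq:flux} gives $\psi'=O((1-z)^{-\lambda})$, which is integrable. Near $z=0$, the Cauchy--Schwarz inequality gives $\psi'=O(z^{-9/4})$, and hence $\psi=O(z^{-5/4})$. Inserting this in \eqref{eq:flux} gives $\psi=O(z^{-1/4})$, and one more iteration gives $\psi'=O(z^{-1/4})$. Thus $\psi$ is continuous on $[0,1]$. With $z_s=1-s(1-z)$, we can rewrite \eqref{eq:flux} as
\[
\psi'(z)=-\frac1{4(1-z)^\lambda}\int_0^1s^{7/2}(1-sz)^{\lambda-1}\phi(sz)\,ds
=\frac1{4z^{9/2}}\int_0^1s^{\lambda-1}z_s^{7/2}\phi(z_s)\,ds .
\]
Using the first formula near $0$ and the second near $1$, we see that $\psi\in C^n([0,1])$ implies $\psi\in C^{n+1}([0,1])$. So $\psi$ is smooth.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mode}}
Apply Lemma~\ref{lem:red} to $G=(-t)^{-3-\lambda_*}\psi(z)$. Each $a_K$ is a mode solution with growth rate $\lambda_*$. If $K\neq0$, then by \eqref{eq:frt} its component $f_{rt}$ is non-zero and homogeneous of degree $-2-\lambda_*$. For $a=D\chi$ we have $f_{rt}=[F^\star_{rt},\chi]=0$. For an infinitesimal Poincar\'e transformation, $f_{rt}$ is a sum of functions homogeneous of degrees $-3$ and $-2$. As $\lambda_*\notin\{0,1\}$, the theorem follows. \qed

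\section{The flow near the blow-up profile}\label{sec:flow}
We give triples the norm $|U|^2=\sum_j|A_j|^2+\sum_j|E_j|^2+\sum_{i<j}|B_{ij}|^2$. Then \eqref{eq:sys} has the form $\partial_tU=M^j\partial_jU+\cN(U)$. Here $\cN$ is a polynomial of degree two, and the $M^j$ are constant symmetric matrices with $\|M^j\xi_j\|\le|\xi|$. In the variables \eqref{eq:simvar} the system becomes
\begin{equation}\label{eq:sim}
\partial_\tau U=(M^j-y^j)\partial_jU-\diag(1,2,2)\,U+\cN(U),\qquad y\in\BB,
\end{equation}
and the constraints keep their form.

Since $M^jy_j-1\le0$ for $|y|=1$, the boundary terms in energy estimates have a favourable sign and no boundary condition is needed. The linear part of \eqref{eq:sim} generates a strongly continuous semigroup on each space $H^m=H^m(\BB)$: one extends the data to $\R^5$, solves, and restricts. For $m\ge3$, $H^m$ is an algebra, and Duhamel's formula gives the standard local theory. Solutions are unique, and higher regularity persists. The data whose solutions exist on a given compact interval form an open subset of $H^m$, on which the solution map is smooth.

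Let $\Phi$ be the time-one map of \eqref{eq:sim}. The system \eqref{eq:sys} is covariant under time-independent gauge transformations, so
\begin{equation}\label{eq:cov}
\Phi(g\cdot U)=g^\flat\cdot\Phi(U),\qquad g^\flat(y)=g(y/\e).
\end{equation}
We fix $L\in SO^+(1,5)$ until Section~\ref{sec:end}. Constants may depend on $L$.

\subsection{The unstable directions}
\begin{lemma}\label{lem:profile}
The profile $Q_L$ is gauge equivalent to a smooth stationary solution $Q=(A^Q,E^Q,B^Q)$ of \eqref{eq:sim} and \eqref{eq:con} with the following properties. Here $\cS$ is the derivative of $\Phi$ at $Q$.
\begin{enumerate}
\item[(i)] For every $y\in\BB$, the map $B^Q(y):\Lambda^2\R^5\to\g$ is an isomorphism.
\item[(ii)] The functions $Z_0=M^j\partial_jQ+\cN(Q)$ and $Z_j=\partial_jQ$, $1\le j\le5$, are linearly independent, and $\cS Z_\mu=\e Z_\mu$.
\item[(iii)] There is a smooth $Z_*\neq0$ with $\cS Z_*=\e^{\lambda_*}Z_*$ which satisfies the linearisation of \eqref{eq:con} at $Q$.
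\end{enumerate}
\end{lemma}

\begin{proof}
Both $C$ and $S$ are Lorentz invariant. So $A^L$ is smooth and self-similar in $C$, and $A^L(S)=0$. In particular $A^L_0(-1,0)=0$. Integration along rays therefore gives $\gamma\in C^\infty(\BB;SO(5))$ with
\[
y^j\partial_j\gamma=\gamma\,A^L_0(-1,y),\qquad \gamma(0)=1 .
\]
The gauge transformation $\gamma(-x/t)$ takes $A^L$ to a self-similar solution $\hat A$ with $\hat A_0=0$. Let $Q$ be its triple at $t=-1$. Property (i) follows from Lemma~\ref{lem:curv}.

The $Z_\mu$ are the derivatives $\partial_\mu$ of the triple of $\hat A$ at $t=-1$. These derivatives solve the linearised system and are homogeneous of one degree less than the triple, so $\cS Z_\mu=\e Z_\mu$. Suppose that $c^\mu Z_\mu=0$. By homogeneity, the curvature of $\hat A$ is then constant along all lines in $C$ with direction $c$. By Lemma~\ref{lem:curv}, its kernel at each point is spanned by the position vector. This forces $c=0$ and proves (ii).

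For (iii), fix $K\ne0$. Pulling $a_K$ back by $L$ and conjugating by $\gamma$ gives a non-trivial mode solution $\hat a$ around $\hat A$ with growth rate $\lambda_*$. Since $\lambda_*>0$, the function
\[
\chi(t,x)=(-t)^{-\lambda_*}\int_0^1s^{\lambda_*-1}\,\hat a_0(-1,-sx/t)\,ds
\]
is smooth in $C$, and it satisfies $\partial_t\chi=\hat a_0$. So $\hat a-D\chi$, with $D$ taken with respect to $\hat A$, is a non-zero mode solution with vanishing time component. Its spatial components and its linearised curvature at $t=-1$ form the required triple $Z_*$.
\end{proof}

We do not know the full spectrum of $\cS$, but the following splitting is enough.

\begin{lemma}\label{lem:split}
There are an integer $k\ge3$, a number $\eta>0$, a bounded projection $P$ on $H^k$ which commutes with $\cS$, and an equivalent norm $\tn{\cdot}$ on $H^k$ such that
\[
\tn{Y}=\max\{\tn{PY},\tn{(1-P)Y}\},
\]
\begin{equation}\label{eq:split}
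\tn{\cS PY}\ge(1+3\eta)\tn{PY},\qquad \tn{\cS(1-P)Y}\le(1+\eta)\tn{(1-P)Y}.
\end{equation}
The range of $P$ contains the linearly independent functions $Z_0,\dots,Z_5,Z_*$.
\end{lemma}

\begin{proof}
Let $Y(\tau)$ be a smooth solution of the linearisation of \eqref{eq:sim} at $Q$. Commuting $k$ derivatives through $-y^j\partial_j$ produces the term $-k\nabla^kY$. The energy estimate therefore reads
\[
\frac12\frac d{d\tau}\|\nabla^kY\|_{L^2}^2\le(C_0-k)\|\nabla^kY\|_{L^2}^2+C_k\|\nabla^kY\|_{L^2}\|Y\|_{H^{k-1}},
\]
where $C_0$ depends on $\|Q\|_{L^\infty}$ but not on $k$. Fix $k\ge\max\{3,C_0+1\}$. The linearised flow is bounded on $H^{k-1}$ for $0\le\tau\le1$, so by Gronwall's inequality and density
\[
\|\cS Y\|_{H^k}\le\e^{-1}\|Y\|_{H^k}+C\|Y\|_{H^{k-1}},\qquad Y\in H^k .
\]
The embedding $H^k\subset H^{k-1}$ is compact. Hence $\|\cS Y\|_{H^k}\le\frac12\|Y\|_{H^k}$ on a closed subspace of finite codimension. Projecting orthogonally onto it, we write $\cS$ as the sum of an operator of norm at most $\frac12$ and an operator of finite rank.

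Consequently the spectrum of $\cS$ outside the closed unit disc consists of finitely many eigenvalues of finite algebraic multiplicity. Let $P$ be the associated Riesz projection, which is real. Choose $\eta>0$ so that all these eigenvalues have modulus greater than $1+3\eta$. The spectral radius formula, applied to $\cS^{-1}$ on the range of $P$ and to $\cS$ on its kernel, yields norms satisfying \eqref{eq:split}. The last assertion follows from Lemma~\ref{lem:profile} and $1<\e^{\lambda_*}<\e$.
\end{proof}

\subsection{Removing the gauge freedom}
The next lemma shows that $P$ does not detect gauge transformations to first order.

\begin{lemma}\label{lem:gauge}
There are $\rho_0,C>0$ such that the following holds. If $U$ and $g$ are smooth and $\|U-Q\|_{H^k}+\|g\cdot U-Q\|_{H^k}\le\rho\le\rho_0$, then
\[
\|g-1\|_{H^{k+1}}\le C\rho,\qquad \|P(g\cdot U-U)\|_{H^k}\le C\rho^2 .
\]
\end{lemma}

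\begin{proof}
Write $g\cdot U=(A',E',B')$. By Lemma~\ref{lem:profile}(i), $B(y)$ is invertible as a map $\Lambda^2\R^5\to\g$. Thus $\Ad_g=B'B^{-1}$ and $\|\Ad_g-1\|_{H^k}\le C\rho$. The group $SO(5)$ is compact with trivial centre, so $\Ad$ is an embedding. Hence $\|g-1\|_{H^k}\le C\rho$. The identity
\[
dg=gA-A'g=(g-1)A-A'(g-1)+(A-A')
\]
then gives the first bound.

It follows that $g=\exp\chi$ with $\chi$ smooth and $\|\chi\|_{H^{k+1}}\le C\rho$. Therefore
\[
g\cdot U-U=\Gamma\chi+O_{H^k}(\rho^2),\qquad \Gamma\chi=\frac d{ds}\Big|_{s=0}\exp(s\chi)\cdot Q .
\]
Differentiating \eqref{eq:cov} gives $\cS^n\Gamma\chi=\Gamma(\chi(\e^{-n}\cdot))$. This sequence is bounded in $H^k$, so $P\Gamma\chi=0$ by \eqref{eq:split}.
\end{proof}

For smooth $U$ we write $d_m(U)=\inf_g\|g\cdot U-Q\|_{H^m}$.

\begin{proposition}\label{prop:cone}
There is $\delta_0>0$ with the following property. Let $U,U'$ be smooth solutions of \eqref{eq:sim} on $[0,\infty)\times\BB$ such that
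\[
\|U(0)-Q\|_{H^k},\ \|U'(0)-Q\|_{H^k}<\delta_0,\qquad d_k(U(n)),\ d_k(U'(n))<\delta_0\quad\text{for all }n\in\mathbb N .
\]
Then $Y=U'(0)-U(0)$ satisfies $\tn{PY}\le\tn{(1-P)Y}$.
\end{proposition}

\begin{proof}
We take $\delta_0=\rho^2$ with $\rho$ small. All constants below are independent of $\rho$ and $n$. Suppose that $\tn{PY}>\tn{(1-P)Y}$.

Choose $g_n$, with $g_0=1$, such that $U_n=g_n\cdot U(n)$ satisfies $\|U_n-Q\|_{H^k}<\rho^2$. Apply the same transformations to the second solution, and put $U_n'=g_n\cdot U'(n)$ and $Y_n=U_n'-U_n$. With $h_n=g_{n+1}(g_n^\flat)^{-1}$, equation \eqref{eq:cov} gives
\[
U_{n+1}=h_n\cdot\Phi(U_n),\qquad Y_{n+1}=\Ad_{h_n}\big(\Phi(U_n')-\Phi(U_n)\big).
\]
Both $\Phi(U_n)$ and $U_{n+1}$ lie within $C\rho^2$ of $Q$. So $\|h_n-1\|_{H^{k+1}}\le C\rho^2$ by Lemma~\ref{lem:gauge}. As long as $\tn{Y_n}\le\rho$, the smoothness of $\Phi$ implies
\[
\tn{Y_{n+1}-\cS Y_n}\le C\rho\,\tn{Y_n}\le\eta\,\tn{Y_n}.
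\]
If in addition $\tn{Y_n}=\tn{PY_n}$, then \eqref{eq:split} yields
\[
\tn{PY_{n+1}}\ge(1+2\eta)\tn{Y_n}\ge\tn{(1-P)Y_{n+1}} .
\]
Both conditions hold for $n=0$, and $Y_0\ne0$. By induction there is an index $n$ with
\[
\rho<\tn{PY_n}=\tn{Y_n}\le C\rho .
\]
In particular $\|U'_n-Q\|_{H^k}\le C\rho$. By hypothesis there is $g$ with $\|g\cdot U_n'-Q\|_{H^k}<\rho^2$. Lemma~\ref{lem:gauge} now gives
\[
PY_n=P(U_n'-g\cdot U_n')+P(g\cdot U_n'-Q)-P(U_n-Q)=O_{H^k}(\rho^2).
\]
This is a contradiction for small $\rho$.
\end{proof}

\subsection{From uniform closeness to closeness of derivatives}
\begin{lemma}\label{lem:upgrade}
For every $m\in\mathbb N$ and $\delta>0$ there is $\delta'>0$ such that every smooth solution of \eqref{eq:sim} and \eqref{eq:con} on $[\tau_0,\infty)\times\BB$ satisfies
\[
\limsup_{\tau\to\infty}\,\dist(U(\tau),Q)<\delta'\quad\Longrightarrow\quad\limsup_{\tau\to\infty}d_m(U(\tau))<\delta .
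\]
\end{lemma}

\begin{proof}
In this proof $F=(E,B)$, and $D$ is the spatial covariant derivative of $U(\tau)$. Constants do not depend on $U$. Taking $\delta'\le1$, we have $\|F\|_{L^\infty}\le C$ for large $\tau$. Fix $\ell\ge1$ and put
\[
n_j=\sum_{i\le j}\|D^iF\|_{L^{2\ell/j}(\BB)},\qquad 0\le j\le\ell .
\]

\begin{claim*}
For large $\tau$ we have $n_j\le Cn_\ell^{j/\ell}$.
\end{claim*}

\noindent
We use a covariant form of the pointwise interpolation inequalities in \cite{MS}. For each $y\in\BB$ there is a spherical cap of directions $\theta$, of fixed size, such that $y+s\theta\in\BB$ for $0\le s\le\frac12$. Let $v$ be a smooth $\g$-valued tensor. After parallel transport along such a segment, Taylor's formula gives
\[
s|D_\theta v(y)|\le|v(y)|+|v(y+s\theta)|+s\int_0^s|D^2v|(y+s'\theta)\,ds' .
\]
Let $\mathfrak M$ be the Hardy--Littlewood maximal operator, applied to norms extended by zero. Averaging over $\theta$ and over $s\in(h/2,h)$ gives $|Dv|\le C(h^{-1}\mathfrak Mv+h\,\mathfrak MD^2v)$ for $0<h\le\frac12$. Optimising in $h$, we obtain
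\[
|Dv|^2\le C\,\mathfrak Mv\,(\mathfrak MD^2v+\mathfrak Mv).
\]
H\"older's inequality and the maximal theorem now give $n_j^2\le Cn_{j-1}n_{j+1}$ for $0<j<\ell$. This convexity inequality implies $n_j\le Cn_0^{1-j/\ell}n_\ell^{j/\ell}$, which proves the claim.

\medskip
Let $\mathcal E=\|D^\ell F\|_{L^2}$. From $n_\ell\le\mathcal E+Cn_{\ell-1}$ and the claim we get $n_\ell\le C(1+\mathcal E)$. Apply $D^\ell$ to the last two equations of \eqref{eq:sys}, use $[\partial_t,D_j]=\ad E_j$ and $[D_i,D_j]=\ad B_{ij}$, and rescale. The result is
\[
\partial_\tau D^\ell F=(M^j-y^j)\partial_jD^\ell F+M^j[A_j,D^\ell F]-(\ell+2)D^\ell F+\sum_{i+i'=\ell-1}D^iF*D^{i'}F,
\]
where $*$ denotes bilinear expressions with constant coefficients. The operator $M^j\ad A_j$ is antisymmetric. Each product in the sum has $L^2$ norm at most $Cn_in_{i'}\le Cn_\ell^{1-1/\ell}$. Hence
\[
\frac12\frac d{d\tau}\mathcal E^2\le-\Big(\ell-\frac12\Big)\mathcal E^2+C\mathcal E(1+\mathcal E)^{1-1/\ell},
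\]
and $\limsup_{\tau\to\infty}\mathcal E\le C_\ell$. By Kato's inequality $|\nabla|v||\le|Dv|$ and Sobolev embedding, $\limsup_{\tau\to\infty}\|D^\ell F\|_{L^\infty}\le C_\ell$ for every $\ell$.

Now fix a large $\tau$ and a gauge in which $\|U(\tau)-Q\|_{L^\infty}<\delta'$. Let $h$ solve $y^j\partial_jh=h\,y^jA_j$ with $h(0)=1$, and define $h_Q$ in the same way from $Q$. By Gronwall's inequality $\|h-h_Q\|_{L^\infty}\le C\delta'$. The triples $h\cdot U(\tau)$ and $h_Q\cdot Q$ are in the radial gauge $y^jA_j=0$, in which
\[
A_j(y)=\int_0^1s\,y^iB_{ij}(sy)\,ds .
\]
This formula shows first that $\|h\cdot U(\tau)-h_Q\cdot Q\|_{L^\infty}\le C\delta'$. It also gives $\|A\|_{C^\ell}\le C\|F\|_{C^\ell}$. The difference $\nabla^{\ell+1}F-D^{\ell+1}F$ involves at most $\ell$ derivatives of $A$ and $F$, so by induction $\|h\cdot U(\tau)\|_{C^{2m}}\le C$. Interpolation gives $\|h\cdot U(\tau)-h_Q\cdot Q\|_{H^m}\le C\sqrt{\delta'}$. Applying the fixed transformation $h_Q^{-1}$, we find $d_m(U(\tau))\le C\sqrt{\delta'}$.
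\end{proof}

\section{Non-genericity of the blow-up}\label{sec:generic}
We will use Cauchy stability in the following form. Suppose that the solution with data $u\in\cX$ is smooth in $C_p$, where $p=(T,X)$, and let $0<t_1<T$. Then for small $\kappa>0$, the solutions with data near $u$ are smooth in
\begin{equation}\label{eq:frustum}
\{0\le t\le t_1+\kappa,\ |x-X|\le T+2\kappa-t\},
\end{equation}
and there they depend continuously on the data, with all derivatives. To obtain the slightly larger region, apply the local theory of Section~\ref{sec:flow} to a small dilation of the data about $(0,X)$.

\subsection{Exciting the unstable mode}
\begin{lemma}\label{lem:perturb}
There are $\delta_1,C>0$, depending only on $Q$, $Z_*$ and $k$, with the following property. Suppose that the solution $U$ with data $u\in\cX$ is smooth in $C_p$, that $T>\e^{-n}$, and that $\|U^p(n)-Q\|_{H^{k+1}}\le\delta\le\delta_1$. Then there are data $u_\eps\in\cX$, defined for small $\eps$, such that $u_\eps-u\to0$ in $C_c^\infty(\R^5)$ as $\eps\to0$. Their solutions $U_\eps$ are smooth in $C_p\cap\{t\le T-\e^{-n}\}$ and satisfy
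\begin{equation}\label{eq:perturb}
\|U^p_\eps(n)-U^p(n)-\eps Z_*\|_{H^k}\le C\delta|\eps| .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_1=T-\e^{-n}$. Choose $\kappa>0$ so that $U$ is smooth in
\[
\mathcal K=\{0\le t\le t_1,\ |x-X|\le T+2\kappa-t\}.
\]
By Lemma~\ref{lem:profile}(i), if $\delta_1$ and $\kappa$ are small, the $B_{ij}$ span $\g$ at each point of the top face of $\mathcal K$.

\smallskip\noindent
\textbf{Solving the constraints.} On the top face we use the variable $y$ and write $U^p(n)=(A,E,B)$ for $|y|\le1+2\kappa\e^n$. Let $Z_*=(\dot A,\dot E,\dot B)$, and extend $\dot A,\dot E$ to smooth functions supported in $|y|\le1+\kappa\e^n$. Let $D^\eps$ and $B^\eps$ be the covariant derivative and the curvature of $A^\eps=A+\eps\dot A$. For small $\eps$, the symmetric operator
\[
\Theta_\eps=-\sum_{i<j}\ad(B^\eps_{ij})^2
\]
on $\g$ is positive definite at each point, because the $B^\eps_{ij}$ span $\g$ and $\g$ has trivial centre. Define
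\[
R_\eps=D^\eps_j(E_j+\eps\dot E_j),\qquad \xi_{ij}=[B^\eps_{ij},\Theta_\eps^{-1}R_\eps],\qquad E^\eps_i=E_i+\eps\dot E_i+D^\eps_j\xi_{ij}.
\]
Then $D_i^\eps D_j^\eps\xi_{ij}=\sum_{i<j}[B^\eps_{ij},\xi_{ij}]=-R_\eps$. So $(A^\eps,E^\eps,B^\eps)$ satisfies \eqref{eq:con}. This triple is smooth in $(\eps,y)$, and it equals $(A,E,B)$ if $\eps=0$ or $|y|\ge1+\kappa\e^n$.

On $\BB$, the linearised constraints for $Z_*$ give
\begin{align*}
\partial_\eps R_\eps|_{\eps=0}&=[A_j-A^Q_j,\dot E_j]+[\dot A_j,E_j-E^Q_j],\\
\partial_\eps B^\eps_{ij}|_{\eps=0}-\dot B_{ij}&=[A_i-A_i^Q,\dot A_j]-[A_j-A_j^Q,\dot A_i].
\end{align*}
Both right-hand sides are $O(\delta)$ in $H^{k+1}$, and $R_0=0$. Therefore
\[
\partial_\eps(A^\eps,E^\eps,B^\eps)|_{\eps=0}=Z_*+O_{H^k}(\delta),
\]
with a constant that depends only on $Q$, $Z_*$ and $k$. This gives \eqref{eq:perturb} for small $\eps$, once we show that $(A^\eps,E^\eps,B^\eps)$ arises from data at $t=0$.

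\smallskip\noindent
\textbf{Solving backwards.} Return to the variables $(t,x)$. Let $W_\eps(t_1)$ be the difference between the new triple and $U(t_1)$, extended by zero to $\R^5$. Let $\tilde U$ be a smooth, compactly supported extension of $U|_{\mathcal K}$, and solve
\[
\partial_tW_\eps=M^j\partial_jW_\eps+\cN(\tilde U+W_\eps)-\cN(\tilde U)
\]
backwards from $t_1$. Zero is a solution of this system. So for small $\eps$, $W_\eps$ exists on $[0,t_1]\times\R^5$ and tends to zero in every Sobolev norm as $\eps\to0$. By finite speed of propagation it is supported in $|x-X|\le T+\kappa-t$. The sum $U_\eps=U+W_\eps$ solves \eqref{eq:sys} in $\mathcal K$.

For solutions of \eqref{eq:sys}, the difference between $B$ and the curvature of $A$ is independent of $t$. Once this difference vanishes, $D_jE_j$ is also independent of $t$. Each point of $\mathcal K$ is joined by a segment in $\mathcal K$ with constant $x$ either to the top face or to the region $|x-X|>T+\kappa-t$, and in both places $U_\eps$ satisfies \eqref{eq:con}. Hence \eqref{eq:con} holds throughout $\mathcal K$, and $u_\eps=u+W_\eps(0)$ belongs to $\cX$.
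\end{proof}

\subsection{The trapped data form a meagre set}
For $\delta>0$ and $n\in\mathbb N$, let $\cT_n$ be the set of pairs $(u,p)\in\cX\times\R^{1+5}$ such that $T>\e^{-n}$, the solution $U$ with data $u$ is smooth in $C_p$, and
\[
d_{k+1}(U^p(\tau))<\delta\qquad\text{for all }\tau\ge n .
\]

\begin{proposition}\label{prop:meagre}
There is $\delta>0$ such that, for every $n$, the projection of $\cT_n$ to $\cX$ is meagre.
\end{proposition}

\begin{proof}
Let $\delta\le\min\{\delta_0,\delta_1\}$. The space $\cX\times\R^{1+5}$ is second countable. It therefore suffices to find, for each $(u_0,p_0)\in\cT_n$, an open neighbourhood $\mathcal O$ such that the projection $\Sigma$ of $\mathcal O\cap\cT_n$ to $\cX$ is nowhere dense.

\smallskip\noindent
\textbf{Moving the blow-up point.} Choose $g$ with $\|g\cdot U_0^{p_0}(n)-Q\|_{H^{k+1}}<\delta$, and regard $g$ as a function of $x$ on a closed ball. The ball is contractible and $SO(5)$ is connected, so $g$ extends to a smooth map on $\R^5$ which equals $1$ outside a compact set. This gauge transformation acts on $\cX$ as a homeomorphism and preserves $\cT_n$. We may thus assume that $g=1$.

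By Cauchy stability in \eqref{eq:frustum}, the map $\Xi(u,p)=U^p(n)\in H^{k+1}$ is defined and continuous on an open neighbourhood $\mathcal O=\mathcal O_1\times\mathcal O_2$ of $(u_0,p_0)$. We may assume that $\mathcal O_2$ is a ball and that $\|\Xi-Q\|_{H^{k+1}}<\delta$ on $\mathcal O$. From \eqref{eq:sys} and \eqref{eq:simvar},
\[
\partial_T\Xi=\e^n\big(M^j\partial_j\Xi+\cN(\Xi)\big),\qquad \partial_{X^j}\Xi=\e^n\partial_j\Xi .
\]
Integrating along a segment, we obtain for $u\in\mathcal O_1$ and $p,p'\in\mathcal O_2$
\begin{equation}\label{eq:move}
\|\Xi(u,p')-\Xi(u,p)-c^\mu Z_\mu\|_{H^k}\le C\delta|c|,\qquad c=\e^n(p'-p).
\end{equation}

\smallskip\noindent
\textbf{Leaving the trapped set.} Let $(u,p)\in\mathcal O\cap\cT_n$, and let $u_\eps$ be given by Lemma~\ref{lem:perturb}. We claim that $u_\eps\notin\overline\Sigma$ for small $\eps\neq0$. Otherwise, by \eqref{eq:perturb} and the continuity of $\Xi$, there is $(u',p')\in\mathcal O\cap\cT_n$ with
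\[
\|\Xi(u',p)-\Xi(u,p)-\eps Z_*\|_{H^k}\le2C\delta|\eps| .
\]
Together with \eqref{eq:move} for $u'$, this gives
\[
Y:=\Xi(u',p')-\Xi(u,p)=\eps Z_*+c^\mu Z_\mu+O_{H^k}\big(\delta(|\eps|+|c|)\big).
\]
By Lemma~\ref{lem:split}, $\eps Z_*+c^\mu Z_\mu$ lies in the range of $P$ and has norm at least $C^{-1}(|\eps|+|c|)>0$. None of these constants depends on $n$ or on the solutions. So if $\delta$ was chosen small enough, then $\tn{PY}>\tn{(1-P)Y}$. This contradicts Proposition~\ref{prop:cone}, applied to $U^p(n+\cdot)$ and $(U')^{p'}(n+\cdot)$, and proves the claim.

A non-empty open subset of $\cX$ contained in $\overline\Sigma$ would contain some $u\in\Sigma$, and hence also $u_\eps$ for small $\eps$. This is impossible, so $\Sigma$ is nowhere dense.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}\label{sec:end}
For each $L$, take $\delta$ from Proposition~\ref{prop:meagre}, and let $\delta'_L$ be the number given by Lemma~\ref{lem:upgrade} with $m=k+1$. Let $\mathcal M_L$ be the set of $u\in\cX$ whose solution is smooth in some cone $C_p$ and satisfies
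\[
\limsup_{\tau\to\infty}\,\dist(U^p(\tau),Q_L)<\delta_L' .
\]
By Lemma~\ref{lem:upgrade}, every such pair $(u,p)$ lies in some $\cT_n$. So $\mathcal M_L$ is meagre.

The map $L\mapsto Q_L$ is continuous into $L^\infty(\BB)$. Hence countably many of the open sets $\{L:\dist(Q_L,Q_{L_i})<\frac12\delta'_{L_i}\}$ cover $SO^+(1,5)$. For each $L$ choose such a set containing it, and put $\delta_L=\frac12\delta'_{L_i}$. If $\limsup_{\tau\to\infty}\dist(U^p(\tau),Q_L)<\delta_L$, then $u\in\mathcal M_{L_i}$ by the triangle inequality. By Baire's theorem, the complement of $\bigcup_i\mathcal M_{L_i}$ contains a dense $G_\delta$ set $\mathcal G$, which has the required property. \qed

\appendix
\section{Omitted computations}\label{app}
\subsection{The potential}\label{app:V}
We verify that the matrix in \eqref{eq:W} is $\mathcal W=12-zV$. For a function $h$ of $z=r^2/t^2$, the chain rule gives
\[
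r^3\,\Box_2(h/r)=4z^2(1-z)h''-2z(1+3z)h'+2h .
\]
We have $b_\pm^{-1}=h_\pm/r$, where now
\[
h_+=\frac1{1-w}=\frac38+\frac5{8z},\qquad h_-=\frac1{1+w}=-\frac32+\frac{10}{5-z}.
\]
It follows that
\[
r^2b_+\Box_2b_+^{-1}=12-\frac{40z}{5+3z},\qquad
r^2b_-\Box_2b_-^{-1}=2-\frac{40z(5+10z+z^2)}{(5-z)^2(5+3z)} .
\]
Furthermore,
\[
r^{-2}bNb=\frac1{(5+3z)^2}\begin{pmatrix}160z^2&-8z(5-z)\\-8z(5-z)&10(5-z)^2\end{pmatrix}.
\]
So the off-diagonal entry of $(12-\mathcal W)/z$ is $V_{+-}$. Using $(5+3z)^2-(5-z)^2=8z(5+z)$, we find the diagonal entries
\begin{gather*}
\frac{40}{5+3z}-\frac{160z}{(5+3z)^2}=\frac{40(5-z)}{(5+3z)^2},\\
\frac{80(5+z)}{(5+3z)^2}+\frac{40(5+10z+z^2)}{(5-z)^2(5+3z)}=\frac{200(55+3z+5z^2+z^3)}{(5-z)^2(5+3z)^2}.
\end{gather*}
The first is $V_{++}$. The second is $V_{--}$, because
\begin{align*}
16(55+3z+5z^2+z^3)-(5-z)^2(5+3z)^2&=255-452z+130z^2+76z^3-9z^4\\
&=(1-z)^2(255+58z-9z^2).
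\end{align*}

\subsection{Bounds for the potential}\label{app:bounds}
The function $V_{+-}$ is a product of positive, decreasing, convex functions on $[0,1]$, and is therefore convex. It lies below the chord through $V_{+-}(0)=1.6$ and $V_{+-}(1)=0.5$, which is the first bound in \eqref{eq:bounds}. On $[0,1]$ we also have $(5-z)(5+3z)=25+10z-3z^2\ge25+7z$. Hence
\[
0<\frac{255+58z-9z^2}{(5-z)^2(5+3z)^2}\le\frac{255+58z}{625+350z}\le\frac{255}{625}.
\]
Since $\frac{25}2\cdot\frac{255}{625}=5.1$, the second bound follows.

\end{document}
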